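\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\osc}{osc}
\newcommand{\leb}{\mathscr{L}}
\newcommand{\dom}{\mathscr{D}}
\newcommand{\form}{\mathscr{E}}
\newcommand{\fourier}{\mathscr{F}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\thet}{\vartheta}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Harnack inequalities without scaling]{Harnack inequalities for complete Bernstein functions of the Laplace operator and for radially decreasing kernels}
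\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly when the scale-invariant Harnack inequality holds for a symmetric non-local operator with measurable coefficients whose kernel is comparable to a radially non-increasing function. We do the same for the boundary Harnack inequality in arbitrary open sets. Both criteria are explicit and do not involve the coefficients, so both inequalities are stable in this class. For a complete Bernstein function of the Laplace operator in dimension at least three, the Harnack inequality holds if and only if the spectral measure of the corresponding Krein's string is doubling.

The proofs rest on a De Giorgi--Nash--Moser theory which requires no scaling condition. We obtain local boundedness and a modulus of continuity of harmonic functions for every kernel in the class, with constants depending only on the dimension and the ellipticity ratio.
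\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A classical theorem of Moser~\cite{m61} asserts that if $u \ge 0$ solves a uniformly elliptic equation in divergence form in a ball $B(x_0, 2r)$, then
\begin{equation}\label{eq:hi}
 \sup_{B(x_0, r)} u \le C \inf_{B(x_0, r)} u ,
\end{equation}
with $C$ independent of $u$, $x_0$ and $r$. The same is true for $(-\Delta)^{\alpha/2}$, provided that $u \ge 0$ in all of $\R^d$. Caffarelli and Silvestre~\cite{cs07} presented this inequality and its boundary counterpart as the first applications of their extension technique: the extension of $u$ solves a local equation with the Muckenhoupt weight $t^{1 - \alpha}$, to which the theory of~\cite{fks82} applies.

Kwaśnicki and Mucha~\cite{km18} showed that the technique covers $\psi(-\Delta)$ for every complete Bernstein function $\psi$; see also the survey~\cite{k24}. The coefficient of the local equation is then an arbitrary Krein's string, which may be singular or vanish on intervals, and the theory of weighted equations is no longer available. This raises the question which of these operators satisfy the two Harnack inequalities. We answer it for a much larger class of operators, which contains all Bernstein functions of $-\Delta$ that vanish at zero and allows for measurable coefficients.

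Many sufficient conditions are known. For kernels of positive order we refer to~\cite{bl02,ck03,ck08,bkkl19} for probabilistic methods and to~\cite{k09,dkp14} for analytic ones. Among translation-invariant operators, Kim and Mimica~\cite{km12} treated a class of Bernstein functions which includes some of order zero, and Grzywny~\cite{g14} treated radially non-increasing kernels under a lower scaling condition. The boundary Harnack inequality was proved for $(-\Delta)^{\alpha/2}$ in Lipschitz domains in~\cite{b97}, and with a constant independent of the open set in~\cite{bkk08}. Extensions to other operators are given in~\cite{ksv12,bkk15,cc24,cw24}.

The work closest to ours is that of Grzywny and Kwaśnicki~\cite{gk18}. For translation-invariant operators with radially non-increasing kernels, they proved a supremum estimate without further assumptions, and the boundary Harnack inequality under a scaling-type condition. Some condition is needed: Malmquist and Murugan~\cite{mm22} found Bernstein functions of $-\Delta$ for which~\eqref{eq:hi} fails. To our knowledge, no condition on the kernel has been shown to be necessary and sufficient for either inequality, even for complete Bernstein functions.

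\subsection{Harnack inequalities}

Let $d \ge 1$, let $b \ge 0$, and let $\nu : (0, \infty) \to [0, \infty)$ be a non-increasing function such that $\int \min(1, |z|^2) \nu(|z|) dz < \infty$. We assume that $b$ and $\nu$ are not both zero. We study the operator $L$ associated with the form
\begin{equation}\label{eq:form}
 \form(u, v) = \int a \nabla u \cdot \nabla v \, dx + \frac{1}{2} \iint (u(x) - u(y)) (v(x) - v(y)) J(x, y) dx dy .
\end{equation}
The matrix $a(x)$ and the kernel $J(x, y)$ are symmetric and measurable, and for some $\Lambda \ge 1$,
\[
 \Lambda^{-1} b I \le a(x) \le \Lambda b I , \qquad \Lambda^{-1} \nu(|x - y|) \le J(x, y) \le \Lambda \nu(|x - y|) .
\]
Nothing else is assumed. Harmonic functions are defined on all of $\R^d$ and solve $L u = 0$ in the weak sense; see Definition~\ref{def:harm}. We use Pruitt's functions~\cite{p81}
\[
 K(r) = \frac{1}{r^2} \biggl( b + \int_{|z| < r} |z|^2 \nu(|z|) dz \biggr) , \qquad T(r) = \int_{|z| \ge r} \nu(|z|) dz ,
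\]
and we write
\[
 h(r) = K(r) + T(r) , \qquad \kappa(r) = K(r) / h(r) \in (0, 1] .
\]
Since $2 \kappa(r) = -r h'(r) / h(r)$, the number $2 \kappa(r)$ is the order of $L$ at scale $r$. For $(-\Delta)^{\alpha/2}$ it is equal to $\alpha$.

\begin{definition}
Let $M \ge 1$. A scale $r > 0$ is \emph{$M$-regular} if
\begin{align}
 \nu(R) & \le M \nu(R + r) \qquad \text{for all } R \ge r , \label{eq:reg1} \\
 \kappa(r)^M h(r) & \le M r^d \nu(r) . \label{eq:reg2}
\end{align}
\end{definition}

We say that $L$ satisfies the \emph{Harnack inequality} if there is $C$ such that~\eqref{eq:hi} holds for every $x_0$, every $r > 0$ and every $u \ge 0$ harmonic in $B(x_0, 2r)$.

\begin{Theorem}\label{Thm:hi}
The operator $L$ satisfies the Harnack inequality if and only if there is $M$ such that every scale $r$ with $\kappa(r) < 1/M$ is $M$-regular.
\end{Theorem}

We say that $L$ satisfies the \emph{boundary Harnack inequality} if there is $C$ with the following property. For every open set $D$, every ball $B = B(x_0, 2r)$, and all $u, v \ge 0$ which are harmonic in $D \cap B$ and vanish on $B \setminus D$,
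\begin{equation}\label{eq:bhi}
 u(x) v(y) \le C u(y) v(x) \qquad \text{for almost all } x, y \in D \cap B(x_0, r) .
\end{equation}

\begin{Theorem}\label{Thm:bhi}
The operator $L$ satisfies the boundary Harnack inequality if and only if there is $M$ such that every scale is $M$-regular.
\end{Theorem}

In both theorems, each of the constants $C$ and $M$ is bounded in terms of the other one, $d$ and $\Lambda$. The sufficient condition of~\cite{gk18} corresponds to the exponent $1$ in place of the exponent $M$ in~\eqref{eq:reg2}.

The criteria involve only $b$ and $\nu$. Hence, if either inequality holds for one choice of $a$ and $J$, then it holds for all of them. For local Dirichlet forms, stability of the elliptic Harnack inequality is a theorem of Barlow and Murugan~\cite{bm18}. For non-local forms, results in this direction were obtained in~\cite{ckw19} under scaling assumptions.

\subsection{Complete Bernstein functions}

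Let $\psi \ne 0$ be a complete Bernstein function with $\psi(0) = 0$. Then
\begin{equation}\label{eq:cbf}
 \psi(\lambda) = b \lambda + \int_{(0, \infty)} \frac{\lambda}{\lambda + s} \, \frac{\sigma(ds)}{s} , \qquad \frac{1}{\psi(\lambda)} = b_* + \int_{[0, \infty)} \frac{\rho(ds)}{\lambda + s}
\end{equation}
for some $b, b_* \ge 0$ and nonnegative measures $\sigma$ and $\rho$; see~\cite{ssv12}. Here $\rho$ is the \emph{spectral measure}~\cite{kw82} of the Krein's string which appears in the extension problem for $\psi(-\Delta)$.

\begin{Theorem}\label{Thm:cbf}
Let $d \ge 3$. The operator $\psi(-\Delta)$ satisfies the Harnack inequality if and only if, for some $C$ and every $\lambda > 0$,
\begin{equation}\label{eq:doubling}
 \rho([0, 2 \lambda]) \le C \rho([0, \lambda]) .
\end{equation}
It satisfies the boundary Harnack inequality if and only if, in addition,
\begin{equation}\label{eq:dual}
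 \psi(\lambda)^2 \rho([0, \lambda]) \le C \sigma((0, \lambda]) .
\end{equation}
\end{Theorem}

In dimensions one and two the answer is given by Theorems~\ref{Thm:hi} and~\ref{Thm:bhi}, but we do not rephrase it in spectral terms.

Theorems~\ref{Thm:hi}--\ref{Thm:cbf} remain true if all statements are restricted to sufficiently small $r$ and sufficiently large $\lambda$. The proofs are the same, because a conclusion at scale $r$ is always derived from the hypothesis at scales not exceeding a constant multiple of $r$.

\subsection{Estimates valid for every kernel}

The following part of the classical theory needs no condition at all. We write $B_r = B(0, r)$.

\begin{Theorem}\label{Thm:dgn}
There are $C, \gamma > 0$, depending only on $d$ and $\Lambda$, such that:
\begin{enumerate}[label={\rm (\alph*)}]
\item if $u \ge 0$ is subharmonic in $B_{2r}$, then $\sup_{B_r} u \le C r^{-d} \int_{\R^d} u$;
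\item if $u \ge 0$ is harmonic in $B_{2r}$, then $\sup_{B_r} u \le C r^{-d} \int_{B_{2r}} u$;
\item if $u$ is bounded on $\R^d$ and harmonic in $B_r$, then
\[
 \osc_{B_s} u \le C \biggl( \frac{h(r)}{h(s)} \biggr)^{\gamma} \|u\|_\infty \qquad \text{for } 0 < s \le r .
\]
\end{enumerate}
\end{Theorem}

In particular, bounded harmonic functions in $\R^d$ are constant, and bounded harmonic functions in any open set are continuous there if $b > 0$ or $\int \nu(|z|) dz = \infty$. Moduli of continuity adapted to the kernel in this way were introduced by Kassmann and Mimica~\cite{km17}, for operators in non-divergence form and under assumptions of the regular variation type.

De Giorgi's method usually relies on a Sobolev inequality, and none is available here: $L$ may even be a bounded operator. We obtain the necessary gain from the other side of the energy inequality. The error term there is bilinear in the solution, and monotonicity of $\nu$ makes it small for functions with small support (Lemma~\ref{lem:gain}). Monotonicity also allows us to cut off a subsolution outside a ball without creating a source term (Lemma~\ref{lem:loc}).

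\bigskip

The article is organised as follows. Section~\ref{sec:pre} contains definitions and standard tools. Theorem~\ref{Thm:dgn} is proved in Sections~\ref{sec:mv}--\ref{sec:growth}. The two directions of Theorems~\ref{Thm:hi} and~\ref{Thm:bhi} are proved in Sections~\ref{sec:suff} and~\ref{sec:nec}, and Theorem~\ref{Thm:cbf} in Section~\ref{sec:krein}. We end with examples and a probabilistic reading of the criteria.

\section{Preliminaries}
\label{sec:pre}

Positive constants $c$ and $C$ depend only on $d$ and $\Lambda$, unless stated otherwise, and $f \approx g$ means $c g \le f \le C g$. Suprema, infima and oscillations are essential ones. Our assumptions are invariant under translations, so results stated for balls centred at the origin will be used for all balls. We write $\form(u) = \form(u, u)$.

\subsection{Pruitt's functions}

Monotonicity of $\nu$ gives, for $t \ge 1$,
\begin{equation}\label{eq:scale}
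 t^{-2} h(r) \le h(t r) \le h(r) , \quad t^{-2} K(r) \le K(t r) \le t^d K(r) , \quad r^d \nu(r) \le C K(r) .
\end{equation}
Thus $h$, $K$ and $\kappa$ take comparable values at comparable scales, and $r^d \nu(r) / h(r) \le C \kappa(r)$. We use these facts without comment. Integrating $h'(r) = -2 K(r) / r$, we find that
\begin{equation}\label{eq:hgrow}
 h(r/2) \ge h(r) + c K(r) .
\end{equation}

\begin{lemma}\label{lem:alt}
For $r > 0$ and $0 < \thet \le 1$, at least one of the following holds:
\begin{enumerate}[label={\rm (\roman*)}]
\item $\thet^2 K(\thet r) \ge K(r) / 2$ and $T(\thet r) \le h(r)$;
\item $|B_r| \nu(\thet r) \ge K(r) / 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta = T(\thet r) - T(r)$. Then $K(r) \le \thet^2 K(\thet r) + \delta$ and $\delta \le |B_r| \nu(\thet r)$. We get~(i) if $\delta \le K(r)/2$, and~(ii) otherwise.
\end{proof}

The average of $1 - \cos(\xi \cdot z)$ over $z \in B_t$ is comparable to $\min(1, t^2 |\xi|^2)$. Since $\nu(|z|)$ is a mixture of indicators of balls, we obtain the known estimate (see~\cite{bgr14})
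\begin{equation}\label{eq:symbol}
 b |\xi|^2 + \int (1 - \cos(\xi \cdot z)) \nu(|z|) dz \approx h(1 / |\xi|) .
\end{equation}
If $|\{u \ne 0\}| \le s^d$, then the unitary Fourier transform satisfies $|\fourier u|^2 \le (2 \pi)^{-d} s^d \|u\|_2^2$, so the ball $\{|\xi| < 1/s\}$ carries at most half of $\|\fourier u\|_2^2$. This yields the Faber--Krahn inequality
\begin{equation}\label{eq:fk}
 \form(u) \ge c h(s) \|u\|_2^2 \qquad \text{if } |\{u \ne 0\}| \le s^d .
\end{equation}

\subsection{Harmonic functions}

Let $\dom$ be the Hilbert space of those $u \in \leb^2(\R^d)$ for which $\form(u) < \infty$, with squared norm $\form(u) + \|u\|_2^2$. If $b > 0$, this includes weak differentiability. If $b = 0$, all gradient terms are omitted. The space $\dom$ is preserved by multiplication by bounded Lipschitz functions and by composition with Lipschitz functions vanishing at zero.

Let $U$ be open. A \emph{test function} in $U$ is an element of $\dom$ with compact support in $U$, and $\dom_0(U)$ is the closure of the set of test functions. If $v \in \dom$ and $0 \le v \le |w|$ for some $w \in \dom_0(U)$, then $v \in \dom_0(U)$. Indeed, if test functions $w_n$ converge to $w$, then the nonnegative test functions $\min(v, |w_n|)$ converge weakly to $v$.

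A \emph{cut-off} in $U$ is a Lipschitz function $\eta : \R^d \to [0, 1]$ with compact support in $U$. If $\eta$ is supported in a ball of radius $C r$ and has Lipschitz constant $C / r$, then $\form(\eta) \le C r^d h(r)$.

\begin{definition}\label{def:harm}
A measurable function $u$ on $\R^d$ is \emph{admissible} in $U$ if $\eta u \in \dom$ for every cut-off $\eta$ in $U$, and $\int_{|y - x| > \eps} |u(y)| \nu(|x - y|) dy$ is a locally bounded function of $x \in U$ for every $\eps > 0$. The integrals defining $\form(u, \ph)$ then converge absolutely for every test function $\ph$ in $U$.

For locally bounded $f$, we write $L u \le f$ in $U$ if $u$ is admissible in $U$ and $\form(u, \ph) \le \int f \ph$ for all test functions $\ph \ge 0$ in $U$. The relations $L u \ge f$ and $L u = f$ are defined likewise. We call $u$ \emph{subharmonic}, \emph{superharmonic} or \emph{harmonic} if $L u \le 0$, $L u \ge 0$ or $L u = 0$, respectively.

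If $B$ is a ball and $D$ is open, then $u$ \emph{vanishes on $B \setminus D$} if $u$ is admissible in $B$ and $\eta u \in \dom_0(D)$ for every cut-off $\eta$ in $B$.
\end{definition}

If $u$ and $v$ are admissible in $U$ and equal in $U$, then
\begin{equation}\label{eq:cut}
 L v = L u + \int J(\cdot, y) (u(y) - v(y)) dy \qquad \text{in } U .
\end{equation}
For a cut-off $\eta$ in $U$, expanding the squares gives the usual localisation formula (compare~\cite{ly88})
\begin{equation}\label{eq:ims}
\begin{aligned}
 \form(\eta u) = \form(u, \eta^2 u) & + \int u^2 \, a \nabla \eta \cdot \nabla \eta \, dx \\
 & + \frac{1}{2} \iint u(x) u(y) (\eta(x) - \eta(y))^2 J(x, y) dx dy .
\end{aligned}
\end{equation}

Let $V$ be a bounded open set and let $f$ be bounded. By~\eqref{eq:fk}, there is a unique $G_V f \in \dom_0(V)$ with $L G_V f = f$ in $V$. Suppose that $u$ is admissible in a neighbourhood of $\overline{V}$. Then $\form(u, \cdot)$ is continuous on $\dom_0(V)$, so an inequality $L u \le f$ in $V$ can be tested with any nonnegative element of $\dom_0(V)$. Since $\form(u, u_+) \ge \form(u_+)$, we have the \emph{maximum principle}: if $L u \le 0$ in $V$ and $u_+ \in \dom_0(V)$, then $u \le 0$. Applying it to $G_V f - u$, we see that
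\begin{equation}\label{eq:comp}
 u \ge 0 \text{ in } \R^d \text{ and } L u \ge f \text{ in } V \quad \text{imply} \quad u \ge G_V f .
\end{equation}
In particular, for $f \ge 0$ the function $G_V f$ is nonnegative and increases with $V$.

\subsection{Kato's inequality}

We need a version which retains the contribution of the negative part. The usefulness of this term in De Giorgi's method was recognised in~\cite{ccv11}.

\begin{lemma}\label{lem:kato}
Let $u$ be admissible in $U$ and let $f$ be locally bounded. Suppose that $\form(u, \ph) \le \int f \ph$ for every test function $\ph$ in $U$ such that $0 \le \ph \le n u_+$ for some $n$. Let $m \ge 0$ be a constant such that $\int J(x, y) u_-(y) dy \ge m$ for $x \in U$. Then
\[
 L u_+ \le (f - m) \ind_{\{u > 0\}} \qquad \text{in } U .
\]
\end{lemma}

\begin{proof}
Let $\ph \ge 0$ be a test function, $\ph_n = \min(\ph, n u_+)$ and $\chi_n = \ph - \ph_n = (\ph - n u_+)_+$. Since $\ph_n u_- = 0$,
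\[
 \form(u_+, \ph_n) = \form(u, \ph_n) - \iint \ph_n(x) u_-(y) J(x, y) dx dy \le \int (f - m) \ph_n .
\]
Next, $\form(\ph - n u_+, \chi_n) \ge \form(\chi_n)$, and therefore
\[
 n \form(u_+, \chi_n) \le \form(\ph, \chi_n) - \form(\chi_n) \le \form(\ph) / 4 .
\]
Thus $\form(u_+, \ph) \le \int (f - m) \ph_n + \form(\ph) / (4n)$, and we let $n \to \infty$.
\end{proof}

We take $m = 0$ everywhere except in Lemma~\ref{lem:loc}. In particular, the positive part of a subharmonic function is subharmonic.

\section{Mean value inequality}
\label{sec:mv}

The kernel does not appear in the conclusions of the next two lemmas. This is the reason why no scaling condition is needed.

\begin{lemma}\label{lem:gain}
Let $w \in \leb^2(\R^d)$ be nonnegative and subharmonic in $B_R$, and suppose that $|\{w > 0\}| \le s^d$. Then for $0 < \ell < R$,
\[
 \int_{B_{R - \ell}} w^2 \le C \, \frac{s}{\ell} \, \|w\|_2^2 .
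\]
\end{lemma}

\begin{proof}
We may assume that $s \le \ell$. Let $\eta$ be a cut-off in $B_R$, equal to $1$ on $B_{R - \ell}$, with Lipschitz constant $2 / \ell$. We use~\eqref{eq:fk} and~\eqref{eq:ims}, and split the double integral at $|x - y| = s$:
\[
 c h(s) \|\eta w\|_2^2 \le \form(\eta w) \le C \frac{s^2}{\ell^2} K(s) \|w\|_2^2 + C \|w\|_1^2 \, \sup_{t \ge s} \, \min\Bigl(1, \frac{t^2}{\ell^2}\Bigr) \nu(t) .
\]
Here $K(s) \le h(s)$ and $\|w\|_1^2 \le s^d \|w\|_2^2$. For $t \ge s$ we have $s^d \nu(t) \le C (s/t)^d h(t) \le C (s/t) h(s)$, while $\min(1, t^2 / \ell^2) \le t / \ell$. The right-hand side is therefore at most $C (s / \ell) h(s) \|w\|_2^2$, and $h(s)$ cancels.
\end{proof}

\begin{lemma}\label{lem:loc}
Let $w \in \leb^1(\R^d)$ be nonnegative and subharmonic in $B_R$. Suppose that $0 < \ell < R$ and $k \ge C_0 \ell^{-d} \|w\|_1$, where $C_0 = (1 + \Lambda^2) / |B_1|$. Then $\ind_{B_R} (w - k)_+$ is subharmonic in $B_{R - \ell}$.
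\end{lemma}

\begin{proof}
Let $u = w - k$ in $B_R$ and $u = \min(w - k, 0)$ elsewhere, so that $u_+ = \ind_{B_R} (w - k)_+$ and $u_- = (k - w)_+$. By~\eqref{eq:cut}, $L u \le \Lambda \nu(\ell) \|w\|_1$ in $B_{R - \ell}$. On the other hand, integrating over $B(x, \ell)$ only,
\[
 \int J(x, y) u_-(y) dy \ge \Lambda^{-1} \nu(\ell) \bigl( k |B_\ell| - \|w\|_1 \bigr) \ge \Lambda \nu(\ell) \|w\|_1 .
\]
It remains to apply Lemma~\ref{lem:kato}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:dgn}(a)]
We first show that if $w \in \leb^2(\R^d)$ is nonnegative and subharmonic in $B_{2 \ell}$, then
\begin{equation}\label{eq:mv2}
 \sup_{B_\ell} w \le C \ell^{-d/2} \|w\|_2 .
\end{equation}
Fix $k > 0$, and set $k_n = 2^{-n} k$, $\ell_n = 2^{-n-2} \ell$ and $R_n = (1 + 2^{-n}) \ell$, so that $R_{n+1} = R_n - 2 \ell_n$. Define
\[
 w_0 = w , \qquad w_{n+1} = \ind_{B_{R_n - \ell_n}} (w_n - 2 k_n)_+ , \qquad q_n = k_n^{-2} \ell_n^{-d} \|w_n\|_2^2 .
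\]
Suppose that $w_n$ is subharmonic in $B_{R_n}$ and that $C_0 q_n \le 1$. The function $v = (w_n - k_n)_+$ is subharmonic in $B_{R_n}$, and
\[
 |\{v > 0\}| \le q_n \ell_n^d , \qquad \|v\|_1 \le q_n k_n \ell_n^d .
\]
Lemma~\ref{lem:loc}, applied to $v$ at the level $k_n$, shows that $w_{n+1}$ is subharmonic in $B_{R_{n+1}}$. Lemma~\ref{lem:gain}, applied to $v$, shows that $q_{n+1} \le C q_n^{1 + 1/d}$. Hence, if $q_0$ is smaller than a suitable constant, the induction continues and $q_n \le q_0$ for all $n$. Then $\|w_n\|_2 \to 0$. Since $w_n \ge (w - 4k)_+$ in $B_\ell$, we get $w \le 4 k$ there. This proves~\eqref{eq:mv2}.

Now let $u$ be as in the theorem, with $\|u\|_1 < \infty$, and write $S(R) = \sup_{B_R} u$. For $r \le R < R' < 2r$ let $\ell = (R' - R)/3$ and $k = C_0 \ell^{-d} \|u\|_1$. By Lemma~\ref{lem:loc}, we can apply~\eqref{eq:mv2} to $\ind_{B_{R'}} (u - k)_+$ in $B(x, 2 \ell)$ for every $x \in B_R$. Thus
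\[
 S(R) \le k + C \ell^{-d/2} \|\ind_{B_{R'}} u\|_2 .
\]
In particular, $S(R)$ is finite for $R < 2r$. Since $\|\ind_{B_{R'}} u\|_2^2 \le S(R') \|u\|_1$, it follows that
\[
 S(R) \le 2^{-d-1} S(R') + C (R' - R)^{-d} \|u\|_1 .
\]
Iteration along the radii $(3 - 2^{-n}) r / 2$ gives $S(r) \le C r^{-d} \|u\|_1$.
\end{proof}

\section{Mean exit time}
\label{sec:exit}

\subsection{Two-sided estimate}

We show that Pruitt's estimate of $G_{B_r} 1$ survives the introduction of measurable coefficients.

\begin{lemma}\label{lem:exit}
We have $G_{B_r} 1 \le C / h(r)$.
\end{lemma}

\begin{proof}
Let $g = G_{B_r} 1$, and for $t \ge 0$ define $s(t) \le r$ by $|\{g > t\}| = |B_{s(t)}|$. Testing the equation with $w = (g - t)_+$, we obtain
\begin{equation}\label{eq:level}
 \form(w) + \iint w(x) (t - g(y))_+ J(x, y) dx dy = \int w .
\end{equation}
We use each term on the left separately. If $s(t) \le s$, then by~\eqref{eq:fk},
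\[
 \|w\|_1^2 \le |B_s| \|w\|_2^2 \le C |B_s| \|w\|_1 / h(s) .
\]
By Chebyshev's inequality, there is $C_1$ such that
\begin{equation}\label{eq:halve}
 s(t) \le s \quad \text{implies} \quad s(t + C_1 / h(s)) \le s/2 .
\end{equation}
Next, since $\nu$ is non-increasing, $\int_{\{g \le \tau\}} \nu(|x - y|) dy \ge T(s(\tau))$ for every $x$. For $t < \sup g$, the second term in~\eqref{eq:level} is therefore at least $\Lambda^{-1} \|w\|_1 \int_0^t T(s(\tau)) d\tau$, and $\|w\|_1 > 0$. Hence
\begin{equation}\label{eq:tailint}
 \int_0^{\sup g} T(s(\tau)) d\tau \le \Lambda .
\end{equation}

Let $r_n = 2^{-n} r$, and let $m$ be the first index with $T(r_m) \ge h(r)/2$, or $m = \infty$ if there is none. For $n < m$ we have $K(r_n) \ge h(r_n)/2$, so $h(r_{n+1}) \ge (1 + c) h(r_n)$ by~\eqref{eq:hgrow}. Thus $t_* = \sum_{n < m} C_1 / h(r_n)$ is at most $C / h(r)$. If $m = \infty$, then~\eqref{eq:halve} gives $g \le t_*$. Otherwise it gives $s(t_*) \le r_m$, and~\eqref{eq:tailint} yields $\sup g \le t_* + 2 \Lambda / h(r)$.
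\end{proof}

The lower bound comes from the following lemma, which will also replace barrier functions in the proof of the boundary Harnack inequality.

\begin{lemma}\label{lem:core}
There is $C_*$ such that if $0 \le w \le S$ in $\R^d$, $\lambda \ge C_* S h(r)$ and $L w \le -\lambda \ind_{\{w > 0\}}$ in $B_{2r}$, then $w = 0$ in $B_r$.
\end{lemma}

\begin{proof}
Suppose that $0 \le w \le S$ and $L w \le -\lambda \ind_{\{w > 0\}}$ in a ball $B(x, R)$. By~\eqref{eq:cut} and Lemma~\ref{lem:kato}, the function $\tilde w = \ind_{B(x, R)} w$ satisfies
\begin{equation}\label{eq:corecut}
 L \tilde w \le -(\lambda - \Lambda S h(\ell)) \ind_{\{\tilde w > 0\}} \qquad \text{in } B(x, R - \ell) .
\end{equation}

Assume now that the inequality for $w$ holds in $B(x, \ell)$, with $\lambda \ge C_1 S h(\ell)$ and $C_1$ large. For a cut-off $\eta$ in this ball equal to $1$ on $B(x, \ell/2)$, formula~\eqref{eq:ims} gives
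\[
 \lambda \int \eta^2 w \le S^2 \form(\eta) \le C S^2 \ell^d h(\ell) .
\]
By~\eqref{eq:corecut}, $\ind_{B(x, \ell/2)} w$ is subharmonic in $B(x, \ell/4)$. Theorem~\ref{Thm:dgn}(a) then gives $w \le C S / C_1 \le S/8$ in $B(x, \ell/8)$. Consequently, if the inequality for $w$ holds in $B_R$ and $\lambda \ge C_1 S h(\ell)$, then $w \le S/8$ in $B_{R - \ell}$.

We apply this repeatedly, with $S_n = 8^{-n} S$, $\ell_n = 2^{-n-2} r$ and $R_n = (1 + 2^{-n}) r$. After the $n$-th step we multiply $w$ by $\ind_{B_{R_n - \ell_n}}$. The new function is bounded by $S_{n+1}$, and by~\eqref{eq:corecut} it satisfies the inequality in $B_{R_{n+1}}$, with $\lambda$ decreased by $\Lambda S_n h(\ell_n)$. Since $S_n h(\ell_n) \le 2^{4-n} S h(r)$, all steps are possible if $C_* = 32 \Lambda + 16 C_1$. Thus $w \le S_n$ in $B_r$ for every $n$.
\end{proof}

By Lemma~\ref{lem:kato}, the above result applies to $w = (1 - \lambda G_{B_{2r}} 1)_+$ with $\lambda = C_* h(r)$. Therefore,
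\begin{equation}\label{eq:exitlow}
 G_{B_{2r}} 1 \ge c / h(r) \qquad \text{in } B_r .
\end{equation}

\subsection{Estimates with tails}

For $u \ge 0$ we define the upper and lower tails
\[
 \tau_r^{\pm}(u) = \frac{1}{h(r)} \int_{|y| > 3r} u(y) \nu(|y| \mp 2r) dy .
\]

\begin{theorem}\label{thm:tails}
Let $u \ge 0$. If $u$ is subharmonic in $B_{3r}$, then
\begin{align}
 \sup_{B_r} u & \le C r^{-d} \int_{B_{3r}} u + C \tau_r^+(u) , \label{eq:up} \\
 \sup_{B_r} u & \le C \sqrt{\kappa(r)} \, \sup_{B_{3r}} u + C \tau_r^+(u) . \label{eq:upk}
\end{align}
If $u$ is superharmonic in $B_{3r}$, then
\begin{equation}\label{eq:low}
 \inf_{B_r} u \ge c \tau_r^-(u) .
\end{equation}
\end{theorem}

\begin{proof}
Let $v = \ind_{B_{3r}} u$. If $u$ is superharmonic, then $L v \ge \Lambda^{-1} h(r) \tau_r^-(u)$ in $B_{2r}$, and~\eqref{eq:low} follows from~\eqref{eq:comp} and~\eqref{eq:exitlow}.

If $u$ is subharmonic and $\tau_r^+(u) < \infty$, then
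\[
 w = \bigl( v - \Lambda h(r) \tau_r^+(u) G_{B_{2r}} 1 \bigr)_+
\]
is subharmonic in $B_{2r}$, and $w \le v \le w + C \tau_r^+(u)$ by Lemma~\ref{lem:exit}. Theorem~\ref{Thm:dgn}(a), applied to $w$, gives~\eqref{eq:up}.

Finally, let $S = \sup_{B_{3r}} u$, and let $\eta$ be a cut-off in $B_{2r}$ equal to $1$ on $B_{3r/2}$. Since $w \le S \ind_{B_{3r}}$, only pairs with $|x - y| < 6r$ contribute to the double integral in~\eqref{eq:ims} for $w$. Hence
\[
 c h(r) \|\eta w\|_2^2 \le \form(\eta w) \le C S^2 r^d K(r) ,
\]
so $\int_{B_{3r/2}} w \le C \sqrt{\kappa(r)} \, S r^d$. We now apply~\eqref{eq:up} to $w$ and the balls $B(x, r/6)$, $x \in B_r$. The tails are at most $C S r^d \nu(r/6) / h(r) \le C \kappa(r) S$, and~\eqref{eq:upk} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:dgn}(b)]
By a covering argument, it suffices to prove that $\sup_{B_r} u \le C m$, where $m = r^{-d} \int_{B_{20r}} u$, for $u \ge 0$ harmonic in $B_{20r}$. By~\eqref{eq:up}, we only need to estimate $\tau_r^+(u)$. The region $|y| < 20 r$ contributes at most $C m$.

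Choose an $r$-net $\{x_i\}$ on the sphere of radius $10 r$, with at most $C$ points. If $|y| \ge 20 r$, then $10 r \le |y - x_i| \le |y| - 9r$ for some $i$, and so $\nu(|y| - 2r) \le \nu(|y - x_i| + 2r)$. By~\eqref{eq:low}, the region $|y| \ge 20r$ contributes at most $C \sum_i \inf_{B(x_i, r)} u \le C m$.
\end{proof}

\section{Growth lemma}
\label{sec:growth}

\subsection{Scales of positive order}

In this part we assume a lower bound for $\kappa$ at a single scale. We begin with Moser's logarithmic estimate; for earlier non-local versions, see~\cite{k09,dkp14}.

\begin{lemma}\label{lem:log}
If $u \ge \eps > 0$ in $\R^d$ and $u$ is superharmonic in $B_{5r}$, then
\[
 \int_{B_r} \int_{B_r} (\log u(x) - \log u(y))^2 dx dy \le C r^{2d} / \kappa(r) .
\]
\end{lemma}

\begin{proof}
Let $v = \log u$, and let $I$ be the left-hand side. We use the test function $\eta^2 / u$, where $\eta$ is a cut-off in $B_{5r}$ equal to $1$ on $B_{4r}$. With $q = (u(y) / u(x))^{1/2}$,
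\[
 (u(x) - u(y)) \biggl( \frac{\eta(x)^2}{u(x)} - \frac{\eta(y)^2}{u(y)} \biggr) = (\eta(x) - \eta(y))^2 - (q \eta(x) - q^{-1} \eta(y))^2 ,
\]
and $(q - q^{-1})^2 \ge (v(x) - v(y))^2$. Similarly,
\[
 a \nabla u \cdot \nabla (\eta^2 / u) = a \nabla \eta \cdot \nabla \eta - a (\nabla \eta - \eta \nabla v) \cdot (\nabla \eta - \eta \nabla v) .
\]
Writing $\omega(z) = \int_{B_{3r}} (v(x + z) - v(x))^2 dx$, we conclude that
\begin{equation}\label{eq:logen}
 b \int_{B_r} |\nabla v|^2 + \int_{B_r} \omega(z) \nu(|z|) dz \le C \form(\eta) \le C r^d h(r) .
\end{equation}

For $0 < t \le r$ let $n = \lceil 2r / t \rceil$. Dividing the segment $[x, y]$ into $n$ equal parts, we get
\[
 I \le n^2 \int_{B_{2r}} \omega(z / n) dz \le n^{d+2} \int_{B_t} \omega(z) dz .
\]
Thus $I \int_{B_t} |z|^2 dz \le C r^{d+2} \int_{B_t} \omega$. Since $\ind_{B_r}(z) \nu(|z|)$ is a mixture of the functions $\ind_{B_t}(z)$,
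\[
 I \int_{B_r} |z|^2 \nu(|z|) dz \le C r^{d+2} \int_{B_r} \omega(z) \nu(|z|) dz .
\]
The classical Poincaré inequality gives $b I \le C r^{d+2} b \int_{B_r} |\nabla v|^2$. Adding these bounds and using~\eqref{eq:logen}, we obtain $K(r) I \le C r^{2d} h(r)$.
\end{proof}

\begin{lemma}\label{lem:growth}
Suppose that $\kappa(r) \ge \kappa_0 > 0$, that $u \ge 0$ is superharmonic in $B_{15r}$, and that $|\{u \ge 1\} \cap B_r| \ge \alpha |B_r|$ with $\alpha > 0$. Then $\inf_{B_r} u \ge c(d, \Lambda, \kappa_0, \alpha) > 0$.
\end{lemma}

\begin{proof}
We will choose a small $\thet \in (0, 1/3)$ and then a small $\delta > 0$. By Lemma~\ref{lem:log}, applied to $u + \eps$ and $B_{3r}$, there is $\eps = \eps(d, \Lambda, \kappa_0, \alpha, \delta) > 0$ such that
\[
 |\{u < \eps\} \cap B_{3r}| \le \delta r^d .
\]
Let $s = \thet r$ and $x \in B_r$. We consider the two cases of Lemma~\ref{lem:alt}.

In case~(i) we apply~\eqref{eq:up} to $v = (\eps - u)_+$ and the ball $B(x, s)$. We have $\int_{B_{3r}} v \le \eps \delta r^d$. If $y \notin B_{3r}$, then $|y - x| > 2r$ and $|y - x| - 2s \ge |y - x| / 2$. Hence
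\[
 \sup_{B(x, s)} v \le C \eps \biggl( \frac{\delta}{\thet^d} + \frac{\delta r^d \nu(s) + T(r)}{h(s)} \biggr) \le C \eps \biggl( \frac{\delta}{\thet^d} + \frac{\thet^2}{\kappa_0} \biggr) .
\]
For suitable $\thet$ and $\delta$ this is at most $\eps/2$, so $u \ge \eps / 2$ in $B(x, s)$.

In case~(ii) we apply~\eqref{eq:low} to $u$ and the ball $B(x, s/6)$. If $\delta / \thet^d$ is small, then $u \ge \eps$ on at least half of the set $\{s/2 < |y - x| < 2s/3\}$. Hence
\[
 \inf_{B(x, s/6)} u \ge c \eps s^d \nu(s) / h(s) \ge c \eps \thet^{d+2} \kappa_0 . \qedhere
\]
\end{proof}

The usual passage from a growth lemma to the weak Harnack inequality uses all smaller scales, where $\kappa$ may be small. We use the symmetry of $\form$ instead.

\begin{theorem}\label{thm:weak}
If $\kappa(r) \ge \kappa_0 > 0$ and $u \ge 0$ is superharmonic in $B_{16r}$, then
\[
 r^{-d} \int_{B_r} u \le C(d, \Lambda, \kappa_0) \inf_{B_r} u .
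\]
\end{theorem}

\begin{proof}
Here the constants may depend on $\kappa_0$. Let $m$ be a median of $u$ on $B_r$. By Lemma~\ref{lem:growth}, $m \le C \inf_{B_r} u$. Set $E = \{u \le m\} \cap B_r$, $B = B_{15r}$ and $g = G_B \ind_E$. For a cut-off $\eta$ in $B_{2r}$ equal to $1$ on $B_r$,
\[
 |E|^2 = \form(g, \eta)^2 \le \form(\eta) \form(g) \le C r^d h(r) \int_E g .
\]
Since $|E| \ge |B_r| / 2$ and $g \le C / h(r)$, it follows that $g \ge c / h(r)$ on a subset of $B_r$ of measure at least $c r^d$. By Lemma~\ref{lem:growth}, $g \ge c / h(r)$ in all of $B_r$.

Thus, if $C_1$ is large and $f = C_1 \ind_E - \ind_{B_r}$, the function $\ph = G_B f$ is positive in $B_r$. Then $\form(\ph_-) \le -\form(\ph, \ph_-) = -\int f \ph_- = 0$, so $\ph \ge 0$ everywhere. Any test function between $0$ and $n \ph$ belongs to $\dom_0(B)$, so Lemma~\ref{lem:kato} gives $L \ph \le f$ in $\R^d$. With a cut-off $\eta$ in $B_{16r}$ equal to $1$ near $\overline{B}$, we obtain
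\[
 0 \le \form(u, \ph) \le \form(\eta u, \ph) \le \int f u \le C_1 m |B_r| - \int_{B_r} u . \qedhere
\]
\end{proof}

\subsection{Modulus of continuity}

\begin{proof}[Proof of Theorem~\ref{Thm:dgn}(c)]
We claim that there is $c_0 \in (0, 1)$ such that for every $t > 0$ and every bounded $v$ harmonic in $B_{15t}$,
\begin{equation}\label{eq:osc}
 \osc_{B_t} v \le (1 - c_0) \osc_{\R^d} v .
\end{equation}
We may assume that $\inf v = 0$ and $\sup v = 1$. If $\kappa(5t) \ge 1/2$, we apply Lemma~\ref{lem:growth} to $2v$ or to $2(1 - v)$. Otherwise $T(5t) \ge c h(t)$. Adding the inequalities~\eqref{eq:low} for $v$ and $1 - v$, we then get
\[
 1 - \osc_{B_t} v \ge \frac{c}{h(t)} \int_{|y| > 3t} \nu(5 |y| / 3) dy \ge c \, \frac{T(5t)}{h(t)} \ge c .
\]
This proves~\eqref{eq:osc}.

Now let $u$ be harmonic in $B_r$, with $0 \le u \le 1$. Fix $\Theta \ge 900$ and define $r_n$ by $h(r_n) = \Theta^n h(r)$ for $n = 0, 1, \ldots$, as long as this is possible. By~\eqref{eq:scale}, $r_{n+1} \le r_n / 30$. Let $\omega_n = \osc_{B_{r_n}} u$ and $\omega_{-1} = 1$.

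Let $\tilde u$ be $u$ truncated at the levels $\inf_{B_{r_n}} u$ and $\sup_{B_{r_n}} u$. Then
\[
 |u - \tilde u| \le \sum_{k = 0}^n \omega_{k-1} \ind_{\R^d \setminus B_{r_k}} .
\]
By~\eqref{eq:cut}, in $V = B_{15 r_{n+1}}$ we have $L \tilde u = f$ with $|f| \le C \sum_{k = 0}^n \omega_{k-1} h(r_k)$. Applying~\eqref{eq:osc} to $\tilde u - G_V f$ and using Lemma~\ref{lem:exit}, we find that
\[
 \omega_{n+1} \le (1 - c_0) \omega_n + C \sum_{k = 0}^n \omega_{k-1} \Theta^{k - n - 1} .
\]
Let $q = 1 - c_0/2$. If $\omega_k \le q^k$ for $k \le n$, then the last term is at most $C q^n / \Theta$. For large $\Theta$ we conclude by induction that $\omega_n \le q^n$. It remains to choose $n$ such that $\Theta^n \le h(s) / h(r) < \Theta^{n+1}$.
\end{proof}

\section{Sufficiency of the criteria}
\label{sec:suff}

In this section the constants may also depend on $M$. For $u \ge 0$ let
\[
 P = \frac{1}{h(r)} \int_{\R^d} u(y) \nu(\max(r, |y|)) dy , \qquad Q = \frac{1}{h(r)} \int_{|y| > 3r} u(y) \nu(|y|) dy .
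\]

\begin{lemma}\label{lem:regular}
There is $\Gamma = \Gamma(M)$ such that if $r$ is $M$-regular and $u \ge 0$ is subharmonic in $B_{\Gamma r}$, then $\sup_{B_{6r}} u \le C P$ and $P \le C Q$.
\end{lemma}

\begin{proof}
Let $n = \lceil 2M \rceil$, $\Gamma = 3n + 9$, $\kappa = \kappa(r)$ and $\beta = r^d \nu(r) / h(r)$. By~\eqref{eq:reg2}, $\kappa^M / M \le \beta \le C$. By~\eqref{eq:reg1}, $\nu(t) \approx \nu(t')$ if $t, t' \ge r$ and $|t - t'| \le 2 \Gamma r$. Admissibility of $u$ implies that $P < \infty$.

For each ball $B(x, r)$ with $|x| < (\Gamma - 3) r$, the upper tail of $u$ is thus at most $C P$. Furthermore, $r^{-d} \int_{B_{\Gamma r}} u \le C P / \beta$. Writing $S_j = \sup_{B_{3jr}} u$, we obtain from~\eqref{eq:up} and~\eqref{eq:upk} that
\[
 S_{n+2} \le C \kappa^{-M} P , \qquad S_j \le C \sqrt{\kappa} \, S_{j+1} + C P \quad \text{for } 2 \le j \le n + 1 .
\]
Hence $S_2 \le C (\kappa^{n/2 - M} + 1) P \le C P$.

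For the second inequality we use~\eqref{eq:ims} with a cut-off $\eta$ in $B_{4r}$ equal to $1$ on $B_{3r}$. The integrand of the double integral vanishes unless at least one of the points lies outside $B_{3r}$ and at least one lies in $B_{4r}$. Considering separately the pairs contained in $B_{6r}$ and the remaining ones, we get
\[
 c h(r) \int_{B_{3r}} u^2 \le \form(\eta u) \le C S_2 h(r) \biggl( \int_{B_{6r} \setminus B_{3r}} u + r^d Q \biggr) \le C h(r) r^d P Q / \beta .
\]
It follows that $(P - Q)^2 \le C \beta^2 r^{-d} \int_{B_{3r}} u^2 \le C P Q$, and so $P \le C Q$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{Thm:hi}]
Let $\Gamma' = \max(\Gamma, 32)$. By chaining smaller balls, it is enough to prove that $\sup_{B_r} u \le C \inf_{B_r} u$ for $u \ge 0$ harmonic in $B_{\Gamma' r}$. If $\kappa(r) \ge 1/M$, this follows from Theorem~\ref{Thm:dgn}(b) and Theorem~\ref{thm:weak} at scale $2r$. Otherwise $r$ is $M$-regular, and Lemma~\ref{lem:regular}, \eqref{eq:reg1} and~\eqref{eq:low} give
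\[
 \sup_{B_r} u \le C Q \le C \tau_r^-(u) \le C \inf_{B_r} u . \qedhere
\]
\end{proof}

As in~\cite{bkk08}, we obtain the boundary Harnack inequality from an approximate factorisation of harmonic functions.

\begin{proof}[Proof of sufficiency in Theorem~\ref{Thm:bhi}]
Let $u \ge 0$ be harmonic in $D \cap B_{\Gamma r}$ and vanish on $B_{\Gamma r} \setminus D$. Set $V = D \cap B_{2r}$ and $g = G_V 1$. We claim that
\begin{equation}\label{eq:factor}
 u \approx h(r) P g \qquad \text{in } B_r .
\end{equation}
If $R < \Gamma r$, then every test function $\ph$ in $B_R$ with $0 \le \ph \le n u$ belongs to $\dom_0(D \cap B_R)$, and so $\form(u, \ph) = 0$. By Lemma~\ref{lem:kato}, $u$ is subharmonic in $B_{\Gamma r}$, and Lemma~\ref{lem:regular} applies.

Let $v = \ind_{B_{3r}} u$. Then $v \le C P$. By~\eqref{eq:cut} and~\eqref{eq:reg1}, $L v = f$ in $V$, where $f \approx h(r) Q \approx h(r) P$ in $B_{2r}$. The lower bound in~\eqref{eq:factor} follows from~\eqref{eq:comp}. For the upper bound, let $\lambda = C_1 h(r) P$ and $w = (v - \lambda g)_+$. Since $w \le u$, the above remark on test functions and Lemma~\ref{lem:kato} show that
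\[
 L w \le -(\lambda - C h(r) P) \ind_{\{w > 0\}} \qquad \text{in } B_{2r} .
\]
As $0 \le w \le C P$, Lemma~\ref{lem:core} gives $w = 0$ in $B_r$ if $C_1$ is large. This proves~\eqref{eq:factor}.

Now suppose that $u$ is as in~\eqref{eq:bhi}. Apply~\eqref{eq:factor} at scale $r / \Gamma$ to finitely many balls with centres in $B(x_0, r)$ which cover $B(x_0, r)$. By~\eqref{eq:reg1}, the quantities $P$ for different centres are comparable. Hence, in $B(x_0, r)$, the function $u$ is comparable to the product of a number depending on $u$ and a function independent of $u$. This implies~\eqref{eq:bhi}.
\end{proof}

\section{Necessity of the criteria}
\label{sec:nec}

The boundary Harnack inequality with $D = \R^d$ and $v = 1$ is the Harnack inequality. Throughout this section we therefore assume that the latter holds, and we allow all constants to depend on the constant in the assumed inequality. We only chain balls along rays, so the arguments apply also when $d = 1$.

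\subsection{Potential of a ball}

Fix $r$, write $\kappa = \kappa(r)$ and $\Omega = B_{20r}$, and for $s \le r$ let
\[
 g_s = h(s) G_\Omega \ind_{B_s} .
\]
This function is superharmonic in $\Omega$ and harmonic in $\Omega \setminus \overline{B_s}$. We have $g_r \le C$ by Lemma~\ref{lem:exit}, and $g_s \ge c$ in $B_{s/2}$ by~\eqref{eq:exitlow}. Hence, by~\eqref{eq:low},
\begin{equation}\label{eq:onejump}
 g_s \ge c s^d \nu(5s) / h(s) \qquad \text{in } B(x, s/2) \text{ whenever } |x| = 3s .
\end{equation}

\begin{lemma}\label{lem:poly}
There is a constant $N$ such that $g_r \ge c \kappa^N$ in $B_{19r} \setminus B_{2r}$.
\end{lemma}

\begin{proof}
Let $\thet = \sqrt{\kappa}$ and $s = \thet r / 5$. In case~(i) of Lemma~\ref{lem:alt} we have $K(5s) \ge h(r)/2 \ge T(5s)/2$. Thus $\kappa(5s) \ge 1/3$, and Lemma~\ref{lem:growth} gives $g_s \ge c$ in $B_{5s}$. In case~(ii), the right-hand side of~\eqref{eq:onejump} is at least $c \thet^{d+2} \kappa$. In both cases $g_s \ge c \thet^{d+4}$ in $B(x, s/2)$ whenever $|x| = 3s$.

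Every point of $B_{19r} \setminus B_{2r}$ is joined to one of these balls by a chain of at most $C (1 + \log(1 / \thet))$ overlapping balls whose doubles lie in $\Omega \setminus \overline{B_s}$. By the Harnack inequality, $g_s \ge c \thet^C$ in $B_{19r} \setminus B_{2r}$. Finally, $g_r \ge c \thet^2 g_s$.
\end{proof}

\begin{lemma}\label{lem:green}
There is $\kappa_1 > 0$ such that if $\kappa < \kappa_1$, then $g_r \le C r^d \nu(10 r) / h(r)$ in $B_{10r} \setminus B_{2r}$.
\end{lemma}

\begin{proof}
Let $m$ be the supremum of $g_r$ over $B_{10r} \setminus B_{2r}$. We first show that
\begin{equation}\label{eq:outside}
 g_r \le C m \qquad \text{in } \R^d \setminus B_{2r} .
\end{equation}
By~\eqref{eq:cut}, if $C_1$ is large, then
\[
 v = \ind_{\R^d \setminus B_{2r}} g_r - m - C_1 r^d \nu(7r) G_\Omega 1
\]
is subharmonic in $V = \Omega \setminus \overline{B_{9r}}$. Its positive part vanishes in $B_{10r}$ and does not exceed $g_r$, so it belongs to $\dom_0(V)$. By the maximum principle, $g_r \le m + C r^d \nu(7r) / h(r)$ outside $B_{2r}$. Since $m \ge c r^d \nu(5r) / h(r)$ by~\eqref{eq:onejump}, this proves~\eqref{eq:outside}.

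Let $|x| = 14 r$. We apply~\eqref{eq:upk} to $B(x, r)$ and split the tail into the integrals over $\Omega \setminus B_{2r}$ and $B_{2r}$:
\[
 \sup_{B(x, r)} g_r \le C \sqrt{\kappa} \, m + C m \, \frac{r^d \nu(r)}{h(r)} + C \, \frac{r^d \nu(10r)}{h(r)} .
\]
By the Harnack inequality, $m$ is at most a constant times the supremum of the left-hand side over such $x$. Hence $m \le C \sqrt{\kappa} \, m + C r^d \nu(10r) / h(r)$, and for small $\kappa$ the first term is absorbed.
\end{proof}

\subsection{Harnack inequality}

\begin{proof}[Proof of necessity in Theorem~\ref{Thm:hi}]
If $\kappa < \kappa_1$, then Lemmas~\ref{lem:poly} and~\ref{lem:green} give $\kappa^N h(r) \le C r^d \nu(r)$. This is~\eqref{eq:reg2}.

Comparing Lemma~\ref{lem:green} with~\eqref{eq:onejump}, we also get $\nu(5r) \le C \nu(10r)$ if $\kappa < \kappa_1$. Using this at the scales $r/5$, $2r/5$, $4r/5$ and $8r/5$, we find $\kappa_2 > 0$ and $C_1$ such that
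\begin{equation}\label{eq:base}
 \nu(r) \le C_1 \nu(16 r) \qquad \text{if } \kappa < \kappa_2 .
\end{equation}

Let $R \ge 14 r$ and let $e$ be a unit vector. Define
\[
 u = \ind_{B(R e, r)} + G_{B_{12r}} f , \qquad f(x) = \int_{B(R e, r)} J(x, y) dy .
\]
Then $u$ is harmonic in $B_{12r}$, and $\sup_{B_{12r}} u \le C r^d \nu(R - 13r) / h(r)$. By~\eqref{eq:low} and~\eqref{eq:upk},
\[
 \inf_{B(5 r e, r)} u \ge c \, \frac{r^d \nu(R)}{h(r)} , \qquad \sup_{B(-5 r e, r)} u \le C \sqrt{\kappa} \sup_{B_{12r}} u + C \, \frac{r^d \nu(R + r)}{h(r)} .
\]
The Harnack inequality in $B_{6r}$ now gives
\begin{equation}\label{eq:step}
 \nu(R) \le C_2 \sqrt{\kappa} \, \nu(R - 13r) + C_2 \nu(R + r) \qquad \text{for } R \ge 14 r .
\end{equation}

Let $M_0 = \max(C_1, 2 C_2)$, and suppose that $\kappa < \kappa_2$ and $C_2 M_0^{13} \sqrt{\kappa} \le 1/2$. We prove that $\nu(R) \le M_0 \nu(R + r)$ for all $R \ge r$, by induction on $\lfloor R / r \rfloor$. For $R < 14r$ this follows from~\eqref{eq:base}. For $R \ge 14r$ the inductive hypothesis gives $\nu(R - 13r) \le M_0^{13} \nu(R)$, so~\eqref{eq:step} yields $\nu(R) \le 2 C_2 \nu(R + r)$. Thus~\eqref{eq:reg1} and~\eqref{eq:reg2} both hold when $\kappa < 1/M$, provided that $M$ is large enough.
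\end{proof}

\subsection{Boundary Harnack inequality}

\begin{proof}[Proof of necessity in Theorem~\ref{Thm:bhi}]
We use sets $D = D_+ \cup D_-$, where $D_\pm$ are balls at a positive distance from each other. If $u = G_D f$, then by~\eqref{eq:cut},
\begin{equation}\label{eq:two}
 \ind_{D_-} u = G_{D_-} \biggl( f + \int_{D_+} J(\cdot, y) u(y) dy \biggr) ,
\end{equation}
and similarly with the signs exchanged. Let $e$ be a unit vector.

First take $D_\pm = B(\pm 21 r e, 20 r)$ and $u_\pm = h(r) G_D \ind_{B(\pm 21 r e, r)}$. These functions are harmonic in $D \cap B_{20r}$, vanish on $B_{20r} \setminus D$, and are bounded by $C$. By Lemma~\ref{lem:poly}, $u_\pm \ge c \kappa^N$ in $B(\pm 5 r e, r)$. By~\eqref{eq:two}, $u_\pm \le C r^d \nu(r) / h(r)$ in $D_\mp$. Applying~\eqref{eq:bhi} to $u_+$ and $u_-$, with $x \in B(5 r e, r)$ and $y \in B(-5 r e, r)$, we obtain
\[
 \kappa^{2N} \le C \bigl( r^d \nu(r) / h(r) \bigr)^2 .
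\]
This is~\eqref{eq:reg2} at every scale.

Next let $R \ge 11 r$, $0 < \eps < r$ and $D_\pm = B(\pm 4 r e, \eps)$. Define
\[
 u_\pm = \ind_{B(\pm R e, r)} + G_D f_\pm , \qquad f_\pm(x) = \int_{B(\pm R e, r)} J(x, y) dy .
\]
These functions are harmonic in $D$ and vanish on $B_{10r} \setminus D$. By Lemma~\ref{lem:exit}, they remain bounded as $\eps \to 0$. Hence~\eqref{eq:two} gives
\begin{align*}
 u_\pm & \ge c r^d \nu(R - 2r) \, G_{D_\pm} 1 && \text{in } D_\pm , \\
 u_\pm & \le \bigl( C r^d \nu(R + 2r) + o(1) \bigr) G_{D_\mp} 1 && \text{in } D_\mp ,
\end{align*}
where $o(1)$ refers to $\eps \to 0$. We insert these bounds into~\eqref{eq:bhi}, with $x \in B(4 r e, \eps/2)$ and $y \in B(-4 r e, \eps/2)$. The factors $G_{D_+} 1(x)$ and $G_{D_-} 1(y)$ are positive by~\eqref{eq:exitlow}, and they cancel. In the limit we obtain $\nu(R - 2r) \le C \nu(R + 2r)$ for all $r > 0$ and $R \ge 11r$. Using this three times, with $r/10$ in place of $r$, we get~\eqref{eq:reg1}.
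\end{proof}

\section{Krein's strings}
\label{sec:krein}

Here we prove Theorem~\ref{Thm:cbf}. Let $d \ge 3$, let $\psi$ be as in~\eqref{eq:cbf}, and write $\lambda = r^{-2}$.

\subsection{Kernels}

The kernel of $(s - \Delta)^{-1}$ at distance $r$ is $r^{2-d} k(r \sqrt{s})$, where
\[
 k(t) = c_d t^{d-2} \int_1^\infty e^{-t p} (p^2 - 1)^{(d-3)/2} dp \approx (1 + t)^{(d-3)/2} e^{-t}
\]
and $k(0)$ is defined by continuity. The operator $\psi(-\Delta)$ corresponds to the form~\eqref{eq:form} with $a = b I$ and $J(x, y) = \nu(|x - y|)$, where
\begin{equation}\label{eq:nu}
 r^d \nu(r) = \frac{1}{\lambda} \int k(r \sqrt{s}) \sigma(ds) .
\end{equation}
By the formula for $k$, the function $\nu$ is a mixture of exponentials, so it is log-convex or zero. Therefore~\eqref{eq:reg1} is equivalent to $\nu(r) \le M \nu(2r)$. By~\eqref{eq:symbol}, and since $\int_0^r t^3 k(t \sqrt{s}) dt \approx (\lambda + s)^{-2}$,
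\begin{equation}\label{eq:hk}
 h(r) \approx \psi(\lambda) , \qquad K(r) \approx \lambda \psi'(\lambda) .
\end{equation}

We need a Tauberian lemma in the spirit of~\cite{hs85}.

\begin{lemma}\label{lem:taub}
Suppose that $F(r) = \int k(r \sqrt{s}) \mu(ds)$ is finite and $F(r/2) \le C_1 F(r)$ for every $r$. Then $F(r) \approx \mu([0, \lambda]) \approx \mu([0, 2 \lambda])$, with constants depending on $d$ and $C_1$.
\end{lemma}

\begin{proof}
Clearly, $F(r) \ge c \mu([0, 2 \lambda])$. Choose $t \ge 1$ such that $2 C_1 k(p) \le k(p/2)$ for $p \ge t$. Then
\[
 F(t r) \le C \mu([0, \lambda]) + \frac{F(t r / 2)}{2 C_1} \le C \mu([0, \lambda]) + \frac{F(t r)}{2} .
\]
Hence $F(r) \le C F(t r) \le C \mu([0, \lambda])$.
\end{proof}

\subsection{A renewal equation}

For fixed $\lambda$ and $|z| < 1$, write
\[
 \frac{\psi(\lambda (1 - z))}{\psi(\lambda)} = 1 - \sum_{n \ge 1} p_n z^n , \qquad \frac{\psi(\lambda)}{\psi(\lambda (1 - z))} = \sum_{n \ge 0} q_n z^n .
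\]
By~\eqref{eq:cbf}, $p_1 = \lambda \psi'(\lambda) / \psi(\lambda) \le 1$, and
\[
 p_n = \frac{1}{\psi(\lambda)} \int \frac{\lambda^n \sigma(ds)}{(\lambda + s)^{n+1}} \quad (n \ge 2) , \qquad q_n = \psi(\lambda) \int \frac{\lambda^n \rho(ds)}{(\lambda + s)^{n+1}} \quad (n \ge 1) .
\]
By~\eqref{eq:hk}, $p_1 \approx \kappa(r)$. Furthermore, $q_0 = 1$ and $q_n = \sum_{j = 1}^n p_j q_{n-j}$. It follows that
\[
 q_1 = p_1 , \qquad q_n \ge p_n , \qquad q_n \ge p_1^n , \qquad q_1 \ge q_2 \ge \ldots
\]

Suppose that $\rho$ satisfies~\eqref{eq:doubling}. Choose an integer $N \ge 2$ such that the doubling constant is at most $2^N$; below the constants may depend on $N$. Summation over dyadic intervals gives
\begin{equation}\label{eq:q}
 q_N \approx q_{2N+1} \approx \psi(\lambda) \rho([0, \lambda]) / \lambda .
\end{equation}
We claim that a scale $r$ is $M$-regular whenever, for some $t \ge 1$ and $c_1 > 0$,
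\begin{equation}\label{eq:key}
 \sigma((0, t \lambda]) \ge c_1 \lambda \psi(\lambda) q_N ,
\end{equation}
where $M$ depends on $d$, $N$, $t$ and $c_1$. Indeed, \eqref{eq:nu} and~\eqref{eq:key} give $r^d \nu(2r) \ge c \psi(\lambda) q_N$, while the decay of $k$ gives $r^d \nu(r) \le C \psi(\lambda) p_N \le C \psi(\lambda) q_N$. This proves~\eqref{eq:reg1}. Since $q_N \ge p_1^N \ge c \kappa(r)^N$, we also get~\eqref{eq:reg2}.

\begin{proof}[Proof of Theorem~\ref{Thm:cbf}]
Suppose that $\rho$ is doubling. In each product $p_j q_{2N+1-j}$, $1 \le j \le 2N$, one of the indices exceeds $N$. Hence
\[
 q_{2N+1} - p_{2N+1} \le 2N q_1 q_N \le C \kappa(r) q_N .
\]
If $\kappa(r)$ is small enough, then $p_{2N+1} \ge c q_N$ by~\eqref{eq:q}. On the other hand, splitting the integral for $p_{2N+1}$ at $t \lambda$, we obtain
\[
 p_{2N+1} \le \frac{\sigma((0, t \lambda])}{\lambda \psi(\lambda)} + \frac{q_N}{(1 + t)^{N+1}} .
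\]
For a large constant $t$ this yields~\eqref{eq:key}. The Harnack inequality follows from Theorem~\ref{Thm:hi}.

Conversely, suppose that the Harnack inequality holds. Let $f \ge 0$ be smooth and compactly supported, and define $u$ by $\fourier u(\xi) = \fourier f(\xi) / \psi(|\xi|^2)$. Since $d \ge 3$ and $\psi(|\xi|^2) \ge \psi(1) \min(1, |\xi|^2)$, the function $u$ is smooth and bounded, and it is harmonic off the support of $f$. By~\eqref{eq:cbf},
\[
 u = b_* f + U * f \ge 0 , \qquad U(x) = |x|^{2-d} \int k(|x| \sqrt{s}) \rho(ds) .
\]
The function $U$ is continuous away from the origin. Letting $f$ approximate the Dirac measure, we get $U(x/2) \le C U(x)$ for $x \ne 0$. By Lemma~\ref{lem:taub}, $\rho$ is doubling.

We turn to the second statement. If~\eqref{eq:doubling} and~\eqref{eq:dual} hold, then~\eqref{eq:q} gives~\eqref{eq:key} with $t = 1$ at every scale, and Theorem~\ref{Thm:bhi} applies.

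Finally, suppose that the boundary Harnack inequality holds. Then $\rho$ is doubling by the first part, and every scale is $M$-regular by Theorem~\ref{Thm:bhi}. Lemma~\ref{lem:taub} gives $\sigma((0, \lambda]) \approx \lambda r^d \nu(r)$. We also have $r^d \nu(r) \ge c \psi(\lambda) q_N$. For small $\kappa(r)$ this was shown above, and for the other scales it follows from~\eqref{eq:reg2} and $q_N \le 1$. Together with~\eqref{eq:q}, these estimates give~\eqref{eq:dual}.
\end{proof}

\section{Examples}
\label{sec:ex}

All conclusions below hold for arbitrary measurable coefficients $a$ and $J$.

\subsection{Operators of positive order}

Suppose that $h(r/t) \ge 2 h(r)$ for some $t > 1$ and all $r$. By~\eqref{eq:symbol}, this is the weak lower scaling condition for the symbol. Since $h(r/t) - h(r) \le C(t) K(r)$, the function $\kappa$ is bounded away from zero, and the Harnack inequality holds with no further assumption. This includes the quasi-relativistic operator $(-\Delta + m^2)^{1/2} - m$, as well as the kernels $r^{-d-\alpha}$ multiplied by any bounded, non-zero, non-increasing nonnegative function. In this class, the boundary Harnack inequality holds exactly when $r^d \nu(r) \approx h(r)$.

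\subsection{Operators of order zero}

Let $b = 0$ and $\nu(r) = r^{-d} \exp(-r^p)$, where $p > 0$. For $r \le 1$ we have $K(r) \approx r^d \nu(r) \approx 1$ and $h(r) \approx \log(e / r)$, while $\kappa(r) \approx 1$ for $r \ge 1$. Thus only~\eqref{eq:reg1} needs to be checked, and the Harnack inequality holds if and only if $p \le 1$. For $p > 1$, and for the truncated kernel $r^{-d} \ind_{(0, 1)}(r)$, it fails even in small balls. In all these cases bounded harmonic functions have a logarithmic modulus of continuity, by Theorem~\ref{Thm:dgn}(c).

\subsection{The role of the second condition}

Let $b = 1$ and $\nu(r) = \eps^d (1 + \eps r)^{-d-1}$. Condition~\eqref{eq:reg1} holds at every scale with $M = 2^{d+1}$. As $\eps \to 0$ with $r$ fixed, $K(r) \to r^{-2}$ and $r^d \nu(r) \to 0$, while $T(r)$ converges to a positive number independent of $r$. Given $M$, we can therefore choose $r$ and then $\eps$ so that $\kappa(r) < 1/M$ and~\eqref{eq:reg2} fails. Hence the Harnack constants of these operators are unbounded as $\eps \to 0$.

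\subsection{A complete Bernstein function without the Harnack inequality}

Let
\[
 \frac{1}{\psi(\lambda)} = \frac{1}{\lambda} + \sum_{n = 1}^\infty \frac{n!}{\lambda + (n!)^2} .
\]
The right-hand side is a Stieltjes function, so $\psi$ is a complete Bernstein function, and $\psi(-\Delta)$ has a local extension problem by~\cite{km18}. The function $\rho([0, \lambda])$ jumps by a factor comparable to $n$ at $\lambda = (n!)^2$. By Theorem~\ref{Thm:cbf}, in dimensions $d \ge 3$ the Harnack inequality fails for $\psi(-\Delta)$, even in small balls.

\section{Probabilistic interpretation}

The following informal remarks are not used above. The operator $-L$ generates a symmetric Markov process, and $G_V 1$ is its mean exit time from $V$. For the equivalence of the analytic and probabilistic notions of harmonicity, see~\cite{c09}. When $a$ and $J$ are invariant under isometries, with $J$ non-increasing, we obtain the isotropic unimodal Lévy processes, which include all subordinate Brownian motions.

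If $\kappa(r)$ is not small, the process explores a ball of radius $r$ before leaving it, and so it forgets its starting point. If $\kappa(r)$ is small, it typically leaves the ball by one long jump made from near the starting point. Condition~\eqref{eq:reg1} says that the law of this jump depends on the starting point by a bounded factor only. Condition~\eqref{eq:reg2} says that covering distance $r$ by one jump is, up to a constant, at least as likely as covering it by many shorter moves. An open set with gaps can block such moves at any scale, which explains why Theorem~\ref{Thm:bhi} requires both conditions at all scales.

\end{document}
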